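\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\avg}{\mathop{\mathrm{avg}}\nolimits}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}
\title{Schoen's Harnack inequality under a lower bound on the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a complete connected Riemannian manifold of dimension
$n\ge3$, $o$ is a point of $M$, $B_r=B(o,r)$, and $p=\frac{n+2}{n-2}$. We write
$|E|$ for the volume of a set $E$ and $\avg_E f=|E|^{-1}\int_Ef$.

We study smooth solutions of
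\begin{equation}\label{eq}
-\Delta u+hu=n(n-2)u^p,\qquad u>0,\quad\mbox{in }B_{2R},
\end{equation}
where $h$ is a smooth function. For $M=\mathbb R^n$ and $h=0$, Schoen \cite{S}
proved
\begin{equation}\label{har}
\sup_{B_R}u\cdot\inf_{B_R}u\le CR^{2-n},
\end{equation}
and deduced a universal bound for the energy of $u$ in $B_R$. Since solutions can
concentrate, there is no bound for $\sup_{B_R}u$ alone.

For harmonic functions and for subcritical exponents, the basic local estimates
need nothing from the metric except a lower bound on the Ricci curvature, see
\cite{CY}, \cite{GS} and \cite{Lu}. The problem treated here is whether this
remains true at the critical exponent. Schoen's proof uses conformal reflections,
and its extensions to curved metrics require the metric to be smoothly close to a
flat one at small scales. As far as we know, (\ref{har}) with a constant $C(n)$
has been open for $\Ric\ge0$, $h=0$, in every dimension $n\ge3$. We prove it in
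all dimensions.

Assume that, for some constant $A\ge1$,
\begin{equation}\label{hyp}
\Ric\ge-AR^{-2},\qquad |h|\le AR^{-2}\qquad\mbox{in }B_{2R}.
\end{equation}
There are two cases.

\medskip
$1^\circ$. $n=3$.

$2^\circ$. $n\ge4$ and, for some constant $\kappa\in\mathbb R$,
$h\equiv\frac{n(n-2)}4\kappa$ and $\Ric\ge(n-1)\kappa$ in $B_{2R}$.

\begin{thm}\label{T1}
Let $u$ solve (\ref{eq}), let (\ref{hyp}) hold, and suppose that we are in Case
$1^\circ$ or Case $2^\circ$. Then (\ref{har}) holds, and
\begin{equation}\label{energy}
\avg_{B_R}\Big(|\nabla u|^2+u^{\frac{2n}{n-2}}\Big)\le CR^{-n}.
\end{equation}
In both inequalities $C$ depends only on $n$ and $A$. In particular $C=C(n)$
when $\Ric\ge0$ and $h=0$.
\end{thm}

\begin{rem}
No bound on the sectional curvature, the injectivity radius or the volume is
assumed, so the metrics may collapse. The Yamabe equation is (\ref{eq}) with
$h=\frac{n-2}{4(n-1)}R_g$. The theorem applies to it when $n=3$ and
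$|\Ric|\le AR^{-2}$, and for Einstein metrics in all dimensions. We do not claim
(\ref{har}) for the Yamabe equation of a general metric when $n\ge4$.
\end{rem}

\begin{rem}\label{R2}
For $n\ge4$, hypothesis (\ref{hyp}) alone is not enough. We show in Section 5
that (\ref{har}) fails in $\mathbb R^n$ for every constant $h>0$. Thus, in the
class $\Ric\ge0$ with $n\ge4$ and $h$ constant, the inequality holds exactly when
$h\le0$.
\end{rem}

Brezis and Li \cite{BL} proved that on a closed three-manifold the equation
$-\Delta u+\lambda u=3u^5$ has no nonconstant positive solution when $\lambda>0$
is below a threshold that depends on the metric. Theorem \ref{T1} makes the
threshold uniform.

\begin{cor}\label{C1}
For $K\ge0$ and $D>0$ there is $\lambda_0=\lambda_0(K,D)>0$ with the following
property. If $M$ is a closed three-manifold with $\Ric\ge-K$ and diameter at most
$D$, and $0<\lambda\le\lambda_0$, then every positive solution of
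$-\Delta u+\lambda u=3u^5$ on $M$ is constant.
\end{cor}

In dimensions four and five, (\ref{hyp}) alone gives a weaker inequality.

\begin{thm}\label{T2}
Let $n=4$ or $5$, let $u$ solve (\ref{eq}), and let (\ref{hyp}) hold. Put
$N=R^{\frac{n-2}2}\sup_{B_R}u$. Then, with $C=C(A)$,
$$
R^{n-2}\sup_{B_R}u\cdot\inf_{B_R}u\le
\begin{cases}
C\log(2+N),& n=4,\\
C(1+N)^{2/3},& n=5.
\end{cases}
$$
\end{thm}

Theorem \ref{T1} comes from a pointwise gradient estimate, which also determines
every solution up to bounded factors.

\begin{thm}\label{T3}
Under the hypotheses of Theorem \ref{T1}, put $m=\inf_{B_R}u$ and
$\mu=R^2m^{\frac2{n-2}}$. There is $C=C(n,A)$ such that
\begin{equation}\label{grad}
\frac{|\nabla u|^2}{u^2}+u^{\frac4{n-2}}\le
\frac C{R^2}\Big(\frac um\Big)^{\frac2{n-2}}\qquad\mbox{in }B_R .
\end{equation}
Moreover there is a set ${\cal S}\subset B_{5R/4}$, possibly empty, with at most
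$C$ points, such that in $B_R$
\begin{equation}\label{sum}
\frac1C\Big(m+\sum_{y\in{\cal S}}\xi_y\Big)\le u\le
C\Big(m+\sum_{y\in{\cal S}}\xi_y\Big),\qquad
\xi_y=\Big(\frac{\mu}{\mu^2+\dist(y,\cdot)^2}\Big)^{\frac{n-2}2},
\end{equation}
and
\begin{equation}\label{vol}
\mu^{-n}|B(y,\mu)|\le CR^{-n}|B_R|\qquad\mbox{for all }y\in{\cal S}.
\end{equation}
\end{thm}

Inequality (\ref{vol}) reverses the Bishop--Gromov inequality. A solution can
concentrate only where the volume ratio at the scale of the bubble is comparable
to the volume ratio at scale $R$.

In Euclidean space, inequalities of the type (\ref{har}) were obtained by moving
planes or spheres by Brezis, Li and Shafrir \cite{BLS} in dimension two, by Chen
and Lin \cite{CL1} for variable coefficients, by Li and Zhang \cite{LZ0} for
general nonlinearities, and by Li and Li \cite{LL} for fully nonlinear equations.
For the critical $p$-Laplace equation, which has no Kelvin transform, Qin and
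Zhang \cite{QZ} recently proved a conditional version by a Pohozaev argument.

On manifolds that are not conformally flat, the closest results are those of Li
and Zhang for the Yamabe equation. They proved (\ref{har}) on small balls for
$n=3,4$ in \cite{LZ1}. In \cite{LZ2} they proved it for $n\le9$, with two-sided
bounds like (\ref{sum}), for solutions whose supremum is comparable to their
value at an interior critical point. Inequalities involving a smaller power of
$\sup u$ were studied by Bahoura \cite{Ba}. The constants in these works depend
on the injectivity radius and on higher order bounds for the metric.

Under $\Ric\ge0$, work on the critical equation has centered on solutions defined
on all of $M$. Fogagnolo, Malchiodi and Mazzieri \cite{FMM}, Catino and
Monticelli \cite{CM}, and Ciraolo, Farina and Polvara \cite{CFP} showed that such
a solution forces $M=\mathbb R^n$ if it has finite energy or suitable decay, or if
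$n\le5$. Letting $R\to\infty$ in (\ref{energy}) shows that the energy is always
finite.

The main step of the paper is Theorem \ref{main}. With $v=u^{-2/(n-2)}$, the
function $P=(|\nabla v|^2+4)/(4v)$ is constant for a standard bubble. It
satisfies a maximum principle when $\Ric\ge0$ and $h=0$. This is a form of the
identity of Obata \cite{O}, see also \cite{GS}, \cite{BV}, \cite{W} and
\cite{CFP}. Near a concentration point the operator in that identity degenerates,
so one cannot directly conclude that $P$ is almost constant around an almost
maximum. We proceed one scale at a time instead. If $P$ is almost constant in mean
at scale $r$, then Laplacian comparison shows that $v$ is close to a bubble
there. This encloses the starting point in a small sublevel set of $v$. The
maximum principle on that set gives an almost maximum of $P$ at scale $2r$. Each
step compares with the original point, so the errors do not add up.

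Extending a bubble estimate outwards in stages is a feature of the moving plane
arguments of Chen and Lin \cite{CL2} and of Li and Zhang \cite{LZ2}. Our
comparison with the squared distance is in the manner of Abresch and Gromoll
\cite{AG} and of Cheeger and Colding \cite{CC}. The choice of the starting point
is Schoen's selection argument. The standard facts that we use are stated in
Appendix A.

\section{Main estimates}

Let $B=B(x_0,1)$ and $\delta>0$. Let $v>0$ and $k$ be smooth functions on $B$ with
\begin{equation}\label{veq}
\Delta v=2nP+kv,\qquad P:=\frac{|\nabla v|^2+4\delta^2}{4v}.
\end{equation}
The model is $v=\delta^2+|x|^2$ in $\mathbb R^n$, for which $k=0$ and $P=1$. Put
$$
\omega(\delta)=1\ \ (n=3),\qquad \omega(\delta)=\log(2+1/\delta)\ \ (n=4),\qquad
\omega(\delta)=1+1/\delta\ \ (n=5).
$$

\begin{thm}\label{main}
For $n\ge3$ there is $\epsilon=\epsilon(n)\in(0,\frac12)$ with the following
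property. Let $0\le\Lambda\le\epsilon$, and suppose that (\ref{veq}) holds with
$$
\Ric\ge-\Lambda,\quad |k|\le\Lambda,\quad P\le1\quad\mbox{in }B,\qquad
P(x_0)\ge1-\epsilon .
$$
Suppose also that one of the following holds:

(a) $k\equiv-\frac n2\kappa$ for a constant $\kappa$, and $\Ric\ge(n-1)\kappa$ in $B$;

(b) $n\le5$ and $\Lambda\,\omega(\delta)\le\epsilon$.

\noindent Then $\sup_Bv\ge10^{-8}$.
\end{thm}

In this section $c$ and $C$ denote positive constants depending only on $n$. Set
$$
Z=1-P\in[0,1],\qquad \sigma=\sqrt v,\qquad U=\sigma^{2-n},\qquad \ell=\sigma(x_0).
$$
Since $P\le1$, we have $v\ge\delta^2$, and we may define $s=\sqrt{v-\delta^2}$.
From the definition of $P$,
\begin{equation}\label{lip}
|\nabla\sigma|^2=P-\frac{\delta^2}v\le1,\qquad
|\nabla s|^2=1-\frac{Zv}{s^2}\le1\quad\mbox{where }s>0 .
\end{equation}
Thus $\sigma$ and $s$ are $1$-Lipschitz in $B(x_0,1/3)$. There is nothing to prove
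if $\ell>10^{-4}$, so we assume $\ell\le10^{-4}$. Then
\begin{equation}\label{rough}
v\le4,\qquad |\nabla v|^2\le4v,\qquad |\Delta v|\le C\qquad\mbox{in }B .
\end{equation}

\begin{lem}\label{L1}
Let $F=\frac12k\nabla v$, so that $|F|\le\Lambda\sigma$. Then, in $B$,
\begin{equation}\label{UZ}
\Delta U\le C\Lambda U,\qquad \dv\big(U^2(\nabla Z+F)\big)\le C\Lambda U^2 .
\end{equation}
Under (a) we also have
\begin{equation}\label{exact}
\dv\big(U^2\nabla(P+\tfrac\kappa4v)\big)\ge0 .
\end{equation}
\end{lem}

\pf By (\ref{veq}), $\Delta U=-\frac{n-2}2(2n\delta^2v^{-2}+k)U$. This gives the
first inequality.

Apply $\Delta$ to $4Pv=|\nabla v|^2+4\delta^2$. Bochner's formula and (\ref{veq})
give
\begin{align*}
4v\Delta P+8\nabla P\cdot\nabla v+4P\Delta v
={}&2|\nabla^2v|^2+2\Ric(\nabla v,\nabla v)\\
&+4n\nabla P\cdot\nabla v+2\nabla v\cdot\nabla(kv).
\end{align*}
We have $|\nabla^2v|^2\ge\frac1n(\Delta v)^2=(2P+\frac1nkv)\Delta v$ and
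$U^2=v^{2-n}$. Hence
\begin{equation}\label{boch}
\dv(U^2\nabla P)\ge\tfrac12v^{1-n}\Big[\Ric(\nabla v,\nabla v)
+\tfrac1nkv\Delta v+\nabla v\cdot\nabla(kv)\Big].
\end{equation}
The last term can be written as
$$
\tfrac12v^{1-n}\nabla v\cdot\nabla(kv)=\dv(U^2F)
-\tfrac12kU^2\Big(\Delta v-(n-1)\frac{|\nabla v|^2}v\Big).
$$
With (\ref{rough}), this proves the second inequality in (\ref{UZ}).

Under (a), add to (\ref{boch}) the identity
$\frac\kappa4\dv(U^2\nabla v)=\frac\kappa4v^{1-n}(v\Delta v-(n-2)|\nabla v|^2)$.
The right side becomes
$\frac12v^{1-n}[\Ric(\nabla v,\nabla v)-(n-1)\kappa|\nabla v|^2]$, which is
nonnegative. \eop

The next lemma spreads the smallness of $Z$ from a point to a ball, even though
$U$ may be very large in parts of that ball.

\begin{lem}\label{L2}
Let $y\in B(x_0,10^{-3})$ and $r=\sigma(y)\le10^{-4}$. Then
\begin{equation}\label{Zavg}
\avg_{B(y,40r)}Z\le C(Z(y)+\Lambda).
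\end{equation}
If $n\le5$, then also
\begin{equation}\label{U2}
\avg_{B(y,40r)}U^2\le Cr^{4-2n}\omega(\delta).
\end{equation}
\end{lem}

\pf Lemma \ref{A2}, applied to $U$ with radius $80r$, gives
\begin{equation}\label{Uavg}
\avg_{B(y,80r)}U\le Cr^{2-n},\qquad
\frac{|\{U>tr^{2-n}\}\cap B(y,40r)|}{|B(y,40r)|}\le Ct^{-\frac n{n-2}} .
\end{equation}
Since $U\le\delta^{2-n}$, it follows that
$$
\avg_{B(y,40r)}U^2\le Cr^{4-2n}\Big(1+\int_1^{(r/\delta)^{n-2}}t^{-\frac2{n-2}}dt\Big).
$$
This proves (\ref{U2}).

In $B(y,r/2)$ we have $r/2\le\sigma\le3r/2$. So (\ref{UZ}) and the weak Harnack
inequality (\ref{weak}), with $a=r^{2n-4}U^2$, give
\begin{equation}\label{small}
\avg_{B(y,r/4)}Z\le C(Z(y)+\Lambda).
\end{equation}
Next, $|\nabla U|\le CU/\sigma$, so $|F\cdot\nabla U|\le C\Lambda U$. By (\ref{UZ}),
$$
\Delta(UZ)=U^{-1}\dv(U^2\nabla Z)+Z\Delta U\le-\dv(UF)+C\Lambda U .
$$
Test this with the function $\zeta$ of Lemma \ref{A1}, for the ball $B(y,80r)$ and
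$\theta=1/320$. Since $|F||\nabla\zeta|\le C\Lambda$, we obtain
$$
\int_{B(y,40r)}UZ\le C\int_{B(y,r/4)}UZ+C\Lambda r^2\int_{B(y,80r)}U .
$$
We have $U\ge cr^{2-n}$ in $B(y,40r)$ and $U\le Cr^{2-n}$ in $B(y,r/4)$. So
(\ref{Zavg}) follows from (\ref{small}) and (\ref{Uavg}). \eop

We now find an approximate center for the bubble.

\begin{lem}\label{L3}
Let $0<\tau<1$. If $\epsilon$ is small, depending only on $n$ and $\tau$, there is
$x_1\in B(x_0,4\ell)$ with $s(x_1)\le\tau\ell$.
\end{lem}

\pf Suppose that $s>\tau\ell$ in $B(x_0,4\ell)$. In this ball $s$ is smooth and,
by (\ref{lip}) and (\ref{rough}),
$$
1-|\nabla s|^2\le\frac{25}{\tau^2}Z,\qquad
|\Delta s|=\frac{\big|\Delta v-2|\nabla s|^2\big|}{2s}\le\frac C{\tau\ell}.
$$
Let $\phi_t$ be the flow of $-\nabla s$. For $0\le t\le3\ell$ it maps $B(x_0,\ell)$
injectively into $B(x_0,4\ell)$, with Jacobian at least $e^{-C/\tau}$. For
$x\in B(x_0,\ell)$,
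$$
\int_0^{3\ell}|\nabla s|^2(\phi_tx)\,dt\le s(x)\le2\ell,\qquad\mbox{hence}\qquad
\ell\le\frac{25}{\tau^2}\int_0^{3\ell}Z(\phi_tx)\,dt .
$$
Integrate over $x$ and use (\ref{Zavg}) with $y=x_0$. This gives
$1\le C\tau^{-2}e^{C/\tau}\epsilon$, which is false for small $\epsilon$. \eop

Call a number $r$ {\it admissible} if $r=2^j\ell$ for an integer $j\ge0$ and there
is a point $y$ with
\begin{equation}\label{adm}
y\in B(x_0,3r),\qquad \sigma(y)=r,\qquad Z(y)\le\epsilon^{1/3}.
\end{equation}
The number $\ell$ is admissible, with $y=x_0$.

\begin{lem}\label{L4}
Let $\tau=\tau(n)$ and then $\epsilon=\epsilon(n)$ be small, and let $x_1$ be given
by Lemma \ref{L3}. Let $r\le10^{-4}$ be admissible, and put
$$
\Omega=\{x\in B(x_1,8r):\ \sigma(x)<2r\}.
$$
Then $x_0\in\Omega$ and $\overline\Omega\subset B(x_1,3r)$. Moreover there is a
point $z$ with $\dist(x_1,z)=4r$.
\end{lem}

\pf Let $y$ be as in (\ref{adm}). Since $B(x_1,32r)\subset B(y,40r)$, Lemma
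\ref{L2} gives
\begin{equation}\label{Z32}
\avg_{B(x_1,32r)}Z\le C\epsilon^{1/3}.
\end{equation}
Let $d=\dist(x_1,\cdot)$ and
$$
W=d^2+65\tau r^2-s^2\qquad\mbox{in }B(x_1,32r).
$$
Since $s\le d+\tau r$, we have $W\ge0$ and $|\nabla W|\le130r$. Also
$W(x_1)\le65\tau r^2$. By the Laplacian comparison (\ref{lap}) and (\ref{veq}),
$$
\Delta W\le2n+C\Lambda-\Delta v\le2nZ+C\Lambda
$$
in the weak sense. Now use (\ref{weak}), (\ref{Z32}) and $Z^n\le Z$:
$$
\avg_{B(x_1,16r)}W\le Cr^2\big(\tau+\epsilon^{\frac1{3n}}\big).
$$
If $W\ge r^2$ at a point of $B(x_1,8r)$, then $W\ge r^2/2$ on a ball of radius
$r/260$, and this average is at least $cr^2$. We fix $\tau$, and then take
$\epsilon$ small, so that this is impossible. These choices do not depend on $r$.
Thus
$$
\sigma^2\ge s^2>d^2-r^2\qquad\mbox{in }B(x_1,8r).
$$
Hence $d^2<5r^2$ in $\Omega$. Also $x_0\in\Omega$, because $d(x_0)<4\ell\le4r$ and
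$\sigma(x_0)=\ell\le r$.

If there is no point $z$ as stated, then $M=B(x_1,4r)$ is a closed manifold. In
that case (\ref{Z32}) gives $0=\avg_M\Delta v\ge2n-C\epsilon^{1/3}$, a
contradiction. \eop

\begin{lem}\label{L5}
Let $\epsilon=\epsilon(n)$ be small. If $r\le10^{-4}$ is admissible, then so is $2r$.
\end{lem}

\pf Take $\Omega$ and $z$ from Lemma \ref{L4}. The boundary $\partial\Omega$ is not
empty, it lies in $B(x_0,6r)$, and $\sigma=2r$ on it. So it is enough to prove
\begin{equation}\label{goal}
\beta:=\min_{\partial\Omega}Z\le C\epsilon^{1/2}.
\end{equation}

Under (a), the maximum of $P+\frac\kappa4v$ over $\overline\Omega$ is attained on
$\partial\Omega$, by (\ref{exact}). Since $|\kappa|\le\Lambda$, we get
$\beta\le Z(x_0)+C\Lambda\le C\epsilon$.

Under (b), let $Y=(\beta-Z)_+$ in $\Omega$ and $Y=0$ elsewhere. This is a Lipschitz
function with $0\le Y\le1$. Testing the second inequality in (\ref{UZ}) with $Y$,
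$$
\int U^2|\nabla Y|^2\le\int U^2F\cdot\nabla Y+C\Lambda\int_\Omega U^2 .
$$
We have $\Omega\subset B(y,40r)$, where $y$ is as in (\ref{adm}). So Young's
inequality, (\ref{U2}) and (b) give
\begin{equation}\label{DY}
\int U^2|\nabla Y|^2\le C\Lambda\int_\Omega U^2\le C\epsilon\,r^{4-2n}|B(x_0,8r)| .
\end{equation}
Let $\rho_i=2^{3-i}r$ and $D_i=B(x_0,\rho_i)$ for $0\le i\le I$, where
$\rho_I=\ell/4$. In $D_i$ we have $\sigma\le\ell+\rho_i\le5\rho_i$, so
$U\ge c\rho_i^{2-n}$. Also $|D_i|\ge c(\rho_i/r)^n|D_0|$. By the Poincar\'e
inequality and (\ref{DY}),
$$
\avg_{D_i}|Y-\avg_{D_i}Y|\le C\rho_i\big(\avg_{D_i}|\nabla Y|^2\big)^{1/2}
\le C\epsilon^{1/2}\,r\Big(\frac{\rho_i}r\Big)^{\frac{n-2}2}.
$$
Since $Y=0$ on $B(z,r)\subset D_0$, the case $i=0$ gives
$\avg_{D_0}Y\le C\epsilon^{1/2}$. Adding the differences of consecutive averages,
we get $\avg_{D_I}Y\le C\epsilon^{1/2}$.

Finally $B(x_0,\ell/2)\subset\Omega$, and $U$ is comparable to $\ell^{2-n}$ in this
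ball. The local maximum estimate (\ref{locmax}), applied there to $\beta-Z$, gives
$$
\beta-Z(x_0)\le C\big(\avg_{D_I}Y+\Lambda\big)\le C\epsilon^{1/2}.
$$
This is (\ref{goal}). \eop

\noindent{\bf Proof of Theorem \ref{main}.}\ The number $\ell$ is admissible. By
Lemma \ref{L5} and induction, some admissible number exceeds $10^{-4}$. By
(\ref{adm}), this number is a value of $\sqrt v$ in $B$. \eop

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}

By scaling we take $R=1$. From now on $c$ and $C$ depend only on $n$ and $A$. Let
$m=\inf_{B_1}u$ and $r_0=1/(200A)$.

We begin with consequences of (\ref{eq}) and (\ref{hyp}) that hold in every
dimension. Lemma \ref{A2} applies to $u$ on $B(y,r_0)$ for every $y\in B_{7/4}$,
with $f=n(n-2)u^p$. If $y,y'\in B_{7/4}$ and $\dist(y,y')\le r_0/2$, it gives
$$
\inf_{B(y,r_0)}u\le\avg_{B(y,r_0/2)}u\le C\avg_{B(y',r_0)}u\le C\inf_{B(y',r_0)}u .
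$$
Follow minimal geodesics to $o$. We see that all these infima are comparable to
$m$, and in the same way that all the volumes $|B(y,r_0)|$ are comparable to
$|B_1|$. In particular
\begin{equation}\label{balls}
|B(y,r)|\ge cr^n|B_1|\qquad\mbox{for }y\in B_{7/4},\ 0<r\le r_0 .
\end{equation}
Covering $B_{7/4}$ by at most $C$ balls of radius $r_0/2$, we obtain
\begin{equation}\label{mass}
\inf_{B_{7/4}}u\ge cm,\qquad \int_{B_{7/4}}(u+u^p)\le Cm|B_1|,
\end{equation}
and, for all $T>0$,
\begin{equation}\label{wk}
|\{u>T\}\cap B_{7/4}|\le C(m/T)^{\frac n{n-2}}|B_1| .
\end{equation}

The function $v=u^{-2/(n-2)}$ satisfies
$$
\Delta v=2nP+kv,\qquad P=\frac{|\nabla v|^2+4}{4v},\qquad k=-\frac{2h}{n-2}.
$$
For Theorem \ref{T1} put $\gamma(a)\equiv1$. For Theorem \ref{T2} put
$\gamma(a)=(\log(2+a))^{-1/2}$ if $n=4$, and $\gamma(a)=(2+a)^{-1/3}$ if $n=5$. In
each case $\gamma\le2$, and $a\gamma(a)^2$ is increasing for $a>0$.

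\begin{prop}\label{PP}
In $B_{3/2}$ we have $P\,\gamma(P)^2\le Cm^{-\frac2{n-2}}$.
\end{prop}

\pf Fix $x\in B_{3/2}$. Let $x_0$ maximize $(\frac14-\dist(x,\cdot))^2P$ over the
closure of $B(x,\frac14)$. With $\epsilon$ from Theorem \ref{main}, put
$$
t=\tfrac14-\dist(x,x_0)>0,\qquad a=\frac{P(x_0)}{1-\epsilon},\qquad
\rho=\frac{\epsilon}{4A}\min\{t,\gamma(a)\}.
$$
Then $a\ge P(x)$ and $at^2\ge P(x)/16$. In $B(x_0,\rho)\subset B_{7/4}$ we have
$P\le(1-\frac\epsilon2)^{-2}P(x_0)\le a$.

Replace $g$ by $\rho^{-2}g$ and $v$ by $v/(a\rho^2)$. Then $P$ becomes $P/a$, $k$
becomes $\rho^2k$, and (\ref{veq}) holds with $\delta=1/(a\rho)$. We may take
$\Lambda=2A\rho^2\le\epsilon$. In Case $2^\circ$, condition (a) of Theorem
\ref{main} holds. In the other situations (b) holds, because $\Lambda\omega(\delta)$
equals
$$
2A\rho^2,\qquad 2A\rho^2\log(2+a\rho),\qquad 2A(\rho^2+a\rho^3)
$$
for $n=3,4,5$ respectively, and each of these is at most $\epsilon$. Theorem
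\ref{main} and (\ref{mass}) now give
$$
Cm^{-\frac2{n-2}}\ge\sup_{B(x_0,\rho)}v\ge10^{-8}a\rho^2
\ge c\min\{at^2,a\gamma(a)^2\}\ge cP(x)\gamma(P(x))^2 .
$$
\eop

\noindent{\bf Proof of Theorem \ref{T1}.}\ Since $P\ge1/v=u^{2/(n-2)}$,
Proposition \ref{PP} gives
\begin{equation}\label{sup}
u\le C/m\qquad\mbox{in }B_{3/2}.
\end{equation}
This proves (\ref{har}). With (\ref{mass}) it also gives
$\int_{B_{3/2}}(u^2+u^{p+1})\le C|B_1|$. Test (\ref{eq}) with $\eta^2u$, where
$\eta$ is supported in $B_{3/2}$, equals $1$ on $B_1$, and satisfies $0\le\eta\le1$
and $|\nabla\eta|\le3$. We get $\int_{B_1}|\nabla u|^2\le C|B_1|$, and
(\ref{energy}) follows. \eop

\noindent{\bf Proof of Theorem \ref{T2}.}\ Use Proposition \ref{PP}, the bound
$P\ge u^{2/(n-2)}$, and the monotonicity of $a\gamma(a)^2$. For $n=4$ they give
$N/\log(2+N)\le C/m$. For $n=5$ they give
$N^{2/3}(2+N^{2/3})^{-2/3}\le Cm^{-2/3}$, that is, $Nm\le C(2+N^{2/3})$. \eop

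\section{Proof of Theorem \ref{T3} and Corollary \ref{C1}}

\noindent{\bf Proof of Theorem \ref{T3}.}\ Again $R=1$, so $\mu=m^{2/(n-2)}$.
Proposition \ref{PP} says that $P\le C/\mu$ in $B_{3/2}$. Dividing by $v$ gives
(\ref{grad}). If $\mu\ge r_0/4$, then (\ref{sup}) gives $u\le Cm$, and we take
${\cal S}=\emptyset$. So assume $\mu<r_0/4$.

\medskip
\noindent{\bf Step 1.}\ {\it There is $c_1=c_1(n,A)>0$ with the following property.
If $y\in B_{5/4}$, $\rho:=u(y)^{-2/(n-2)}\le r_0$, and $u\le2^{\frac{n-2}2}u(y)$ in
$B(y,\rho)$, then $u(y)\ge c_1/m$.}

Indeed $|\Delta u|\le C\rho^{-2}u$ in $B(y,\rho)$. By the Harnack inequality,
$u\ge cu(y)$ in $B(y,\rho/4)$. So (\ref{balls}) and (\ref{mass}) give
$u(y)^{-1}=\rho^nu(y)^p\le Cm$.

\medskip
\noindent{\bf Step 2.}\ {\it The set ${\cal S}$ and the lower bound.} Let
${\cal H}=\{y\in B_{5/4}:u(y)\ge c_1/m\}$. Let ${\cal S}$ be a maximal subset of
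${\cal H}$ whose points are at mutual distance at least $\mu$. For $y\in{\cal S}$
we have $v(y)\le C\mu$. Since $|\nabla\sqrt v|^2\le P\le C/\mu$, it follows that
$$
v\le C\,\frac{\mu^2+\dist(y,\cdot)^2}{\mu},\qquad\mbox{that is,}\qquad u\ge c\,\xi_y
\qquad\mbox{in }B(y,1/4).
$$
In particular $u\ge c/m$ in $B(y,\mu)$. Note that $m^{p+1}=\mu^n$. So (\ref{mass})
gives
$$
\Big|\bigcup_{y\in{\cal S}}B(y,\mu)\Big|\le C\mu^n|B_1| .
$$
This proves (\ref{vol}). The balls $B(y,\mu/2)$ are disjoint, so (\ref{balls})
bounds the number of points of ${\cal S}$. In $B_1\setminus B(y,1/4)$ we have
$\xi_y\le Cm\le Cu$. The lower bound in (\ref{sum}) follows.

\medskip
\noindent{\bf Step 3.}\ {\it The upper bound.} Let $x\in B_1$ and
$d=\min\{\dist(x,{\cal S}),r_0\}$, with $d=r_0$ if ${\cal S}$ is empty. If
$d\le4\mu$, the bound at $x$ follows from (\ref{sup}).

Otherwise $B(x,d/2)$ does not meet ${\cal H}$. Let $y$ maximize
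$(\frac d2-\dist(x,\cdot))^{\frac{n-2}2}u$ over this ball, and put
$t=\frac d2-\dist(x,y)$. Then $u\le2^{\frac{n-2}2}u(y)$ in $B(y,t/2)$. Since
$y\notin{\cal H}$, Step 1 shows that $u(y)^{-2/(n-2)}>t/2$. Hence
$u\le Cd^{-\frac{n-2}2}$ in $B(x,d/4)$. By the Harnack inequality, $u>cu(x)$ in
$B(x,d/16)$. Now (\ref{balls}) and (\ref{wk}) give
$d^n\le C(m/u(x))^{n/(n-2)}$. Therefore
$$
u(x)\le Cmd^{2-n}\le C\Big(m+\sum_{y\in{\cal S}}\xi_y(x)\Big).
$$
\eop

\noindent{\bf Proof of Corollary \ref{C1}.}\ Rescale so that $D=1/2$, and assume
$\lambda\le1$. Then $B_1=M$, and Theorem \ref{T1} applies with $R=1$ and with $A$
depending only on the original $K$ and $D$. Let $N=\max u$ and $m=\min u$, so that
$Nm\le C$.

Put $\rho=\min\{N^{-2},r_0\}$. By the Harnack inequality, $u\ge cN$ in the ball of
radius $\rho/4$ about a maximum point. Integrate the equation over $M$, and use
(\ref{balls}) and (\ref{mass}):
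$$
c\min\{N^{-1},N^5\}\le3\avg_Mu^5=\lambda\avg_Mu\le C\lambda m .
$$
If $N\ge1$, this gives $c\le C\lambda Nm\le C\lambda$, which is false for small
$\lambda$. So $N<1$, and then $N^4\le C\lambda$. Multiply the equation by
$u-\avg_Mu$ and integrate. With the Poincar\'e inequality on $M$, we get
$$
\int_M|\nabla u|^2\le15N^4\int_M(u-\avg_Mu)^2\le C\lambda\int_M|\nabla u|^2 .
$$
Hence $u$ is constant when $\lambda$ is small. \eop

\section{A discussion of the case $n\ge4$, $h>0$}

Here we prove the claim in Remark \ref{R2}. Let $M=\mathbb R^n$ with $n\ge4$, and
let $h>0$ be constant. Let $u=u_a$ be the radial solution of
$-\Delta u+hu=n(n-2)|u|^{p-1}u$ with $u(0)=a>0$. It exists for all $r$, since the
energy of the ordinary differential equation is nonincreasing. The Pohozaev
identity reads
$$
h\int_0^rt^{n-1}u^2\,dt=-\frac{n-2}2r^{n-1}uu'
+\frac{r^n}2\Big(hu^2-u'^2-(n-2)^2|u|^{p+1}\Big).
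$$
At a zero of $u$ the right side would be nonpositive. So $u>0$ everywhere.

Let $m=\inf_{B_1}u$. By (\ref{mass}) there is $r\in[\frac12,1]$ with $u(r)\le Cm$,
and
$$
-r^{n-1}u'(r)\le n(n-2)\int_0^rt^{n-1}u^p\,dt\le Cm .
$$
The identity therefore gives $\int_{B_{1/2}}u^2\le Cm^2$, with $C$ independent of $a$.

As $a\to\infty$, the functions $w_a(y)=a^{-1}u_a(a^{-2/(n-2)}y)$ converge locally
uniformly to $(1+|y|^2)^{-\frac{n-2}2}$. For $n=4$ this limit is not in $L^2$. By
Fatou's lemma, for every $n\ge4$,
$$
C(am)^2\ge a^2\int_{B_{1/2}}u_a^2
=a^{\frac{2(n-4)}{n-2}}\int_{|y|<\frac12a^{2/(n-2)}}w_a^2\longrightarrow\infty .
$$
Thus (\ref{har}) fails. This shows that some unbounded factor is needed in Theorem
\ref{T2}. We do not prove that the factors given there are the smallest possible.

\section{Appendix A: Standard estimates and a cut-off function}

Suppose that $\Ric\ge-\Lambda$ in $B(y,20r)$, where $0\le\Lambda r^2\le1$. Write
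$D_t=B(y,t)$ and $d=\dist(y,\cdot)$. The Laplacian and volume comparison theorems
give
\begin{equation}\label{lap}
\Delta d^2\le2n+\Lambda d^2\ \mbox{ weakly in }D_r,\qquad
|D_t|\ge c(n)(t/r)^n|D_r|\ \mbox{ for }t\le r .
\end{equation}
The Poincar\'e--Sobolev inequality (\cite{Bu}, \cite{SC}, \cite{HK}) states that,
for Lipschitz $W$,
\begin{equation}\label{sob}
\Big(\avg_{D_r}|W-\avg_{D_r}W|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}
\le C(n)r^2\avg_{D_r}|\nabla W|^2 .
\end{equation}
If $\Lambda r^2>1$, it holds with a constant that also depends on an upper bound
for $\Lambda r^2$.

Moser iteration then gives the following estimates, see \cite{SC} and
\cite[Theorems 8.17 and 8.18]{GT}. Let $b\ge1$ and let $a$ be a function with
$b^{-1}\le a\le b$. Let $W$ be Lipschitz in $D_r$, and put
$e=r\sup_{D_r}|\Phi|+r^2(\avg_{D_r}|f|^n)^{1/n}$. If $W\ge0$ and
$\dv(a\nabla W+\Phi)\le br^{-2}W+f$ weakly in $D_r$, then
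\begin{equation}\label{weak}
\avg_{D_{r/2}}W\le C(n,b)\Big(\inf_{D_{r/2}}W+e\Big).
\end{equation}
If $W$ has any sign and $\dv(a\nabla W+\Phi)\ge-br^{-2}|W|+f$ weakly in $D_r$, then
\begin{equation}\label{locmax}
\sup_{D_{r/4}}W\le C(n,b)\Big(\avg_{D_{r/2}}W_++e\Big).
\end{equation}
Together they give the Harnack inequality
$\sup_{D_{r/4}}W\le C(n,b)\inf_{D_{r/4}}W$ for $W>0$ with $|\Delta W|\le br^{-2}W$.

\begin{lem}\label{A1}
For $0<\theta<1$ there is a Lipschitz function $\zeta$, vanishing outside $D_r$,
such that $0\le\zeta\le1$, $\zeta\ge c$ in $D_{r/2}$, $|\nabla\zeta|\le C/r$, and
weakly
$$
r^2\Delta\zeta\ge c\,{\bf 1}_{D_{r/2}}-C\,{\bf 1}_{D_{\theta r}} .
$$
Here $c,C>0$ depend only on $n$ and $\theta$.
\end{lem}

\pf Take $\zeta=(1-d^2/r^2)_+^q$ with $q\ge3$ and $4(q-1)\theta^2\ge2n+2$. By
(\ref{lap}),
$$
r^2\Delta\zeta\ge q\Big(1-\frac{d^2}{r^2}\Big)_+^{q-2}
\Big[4(q-1)\frac{d^2}{r^2}-2n-1\Big].
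$$
The bracket is at least $1$ outside $D_{\theta r}$. \eop

\begin{lem}\label{A2}
Let $\Ric\ge-(2r)^{-2}$ in $D_{40r}$. Let $U>0$ and $f\ge0$ be smooth, with
$\Delta U\le r^{-2}U-f$ in $D_{2r}$. Put $m=\inf_{D_r}U$. Then, with $C=C(n)$ and
for all $T>0$,
$$
\avg_{D_r}U+r^2\avg_{D_{r/2}}f\le Cm,\qquad
|\{U>T\}\cap D_{r/2}|\le C\Big(\frac mT\Big)^{\frac n{n-2}}|D_{r/2}| .
$$
\end{lem}

\pf The bound for $\avg_{D_r}U$ is (\ref{weak}). Take $\zeta$ from Lemma \ref{A1}
with $\theta=1/2$, so that $\Delta\zeta\ge-Cr^{-2}$. Testing the inequality for $U$
with $\zeta$ gives the bound for $f$.

Let $U_T=\min\{U,T\}$ and $\Theta=\int_0^U(T-t)_+\,dt$. Then $0\le\Theta\le TU$ and
$\Delta\Theta\le r^{-2}TU-|\nabla U_T|^2$. Test this with $\zeta$, and note that
$U_T^2\le TU$. We obtain
$$
\avg_{D_{r/2}}\big(r^2|\nabla U_T|^2+U_T^2\big)\le CTm .
$$
By (\ref{sob}),
$T^2\big(|\{U>T\}\cap D_{r/2}|/|D_{r/2}|\big)^{\frac{n-2}n}\le CTm$. \eop

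\end{document}
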